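\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Stability with bubbling for the $\sigma_k$-Yamabe equation]{Sharp stability with bubbling for the $\sigma_k$-Yamabe equation on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $2\le k<n/2$. We show that a $k$-admissible conformal metric on $\Sn$ with bounded volume and almost constant $\sigma_k$-curvature is close to a sum of finitely many round metrics. The $L^1$-deviation of the curvature from a constant bounds three quantities linearly: the $2k$-th power of the $W^{1,2k}$-distance to such a sum, the distance between the volume measures, and the interaction of the summands. All three rates are optimal for any number of bubbles.

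As a consequence, Struwe's global compactness theorem holds for admissible Palais--Smale sequences of the total $\sigma_k$-curvature. Earlier stability results for $k\geq2$ concern almost minimizers, where only one bubble can occur.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Metrics of constant $\sigma_k$-curvature}
Let $g_*$ be the round metric on $\Sn$ and let $g$ be conformal to it. The $\sigma_k$-curvature of $g$ is the $k$-th elementary symmetric function of the eigenvalues of the Schouten tensor
\[
A_g=\frac1{n-2}\Big(\operatorname{Ric}_g-\frac{R_g}{2(n-1)}\,g\Big).
\]
The metric is \emph{$k$-admissible} if these eigenvalues lie in the cone $\Gamma_k^+=\{\sigma_1>0,\dots,\sigma_k>0\}$. If such a metric has constant $\sigma_k$-curvature, then it is round. This is due to Obata \cite{Ob} for $k=1$ and to Viaclovsky \cite{V00} for $k\ge2$; see also \cite{LL}.

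What can be said if the curvature is only close to a constant? For $k=1$, Struwe \cite{St} proved that the metric then splits into finitely many almost round pieces, called bubbles. The optimal rates in his theorem were found in \cite{CFM,FG,DSW}. For $k\ge2$ the equation is fully nonlinear, and to our knowledge even the qualitative statement has been open. Frank and Peteranderl \cite[Subsection 1.4]{FP} name two obstacles to concentration compactness in this setting: admissibility is hard to localize, and the energy does not control second derivatives.

We prove both the decomposition and a sharp quantitative form of it in the whole range $2\le k<n/2$, which we assume from now on.

\subsection{Functional formulation on $\Sn$}
Set
\[
a=\frac{n-2k}{2k},\qquad q=\frac na=\frac{2kn}{n-2k},\qquad g_v=v^{2/a}g_*\,.
\]
The volume form of $g_v$ is $v^q\dd\omega$. A smooth function $v>0$ is called \emph{admissible} if $g_v$ is $k$-admissible. We use the normalized curvatures
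\[
p_l(v)=\binom nl^{-1}\sigma_l(2g_v^{-1}A_{g_v}),
\]
which equal $1$ for $v=1$, and measure the failure of the equation $p_k(v)=1$ by
\[
\delta(v)=\int_{\Sn}|p_k(v)-1|\,v^q\dd\omega\,.
\]
The round metrics of curvature one correspond to the \emph{bubbles}
\[
U_\zeta(\omega)=(\zeta_0-\zeta'\cdot\omega)^{-a},\qquad \zeta=(\zeta_0,\zeta')\in\mathbb H^{n+1}=\{\zeta_0^2-|\zeta'|^2=1,\ \zeta_0>0\}.
\]
Given $\zeta_1,\dots,\zeta_\nu\in\mathbb H^{n+1}$, we write $U_i=U_{\zeta_i}$. We denote by $d_{il}$ the hyperbolic distance of $\zeta_i$ and $\zeta_l$, and define the interaction
\[
m_{il}=\big(\cosh(d_{il}/2)\big)^{-(n-2k)}.
\]
Finally, $\|\cdot\|$ is the norm of $W^{1,2k}(\Sn)$ and $\|\cdot\|_p$ that of $L^p(\Sn)$. Our distance is
\begin{equation}\label{eq:dist}
\mathcal D(v;\zeta_1,\dots,\zeta_\nu)=\Big\|v-\sum_{i}U_i\Big\|^{2k}+\Big\|v^q-\sum_iU_i^q\Big\|_1+\sum_{i<l}m_{il}\,.
\end{equation}
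The value $\nu=0$ is allowed, with empty sums equal to zero.

\subsection{A quantitative bubble decomposition}

\begin{theorem}[Quantitative stability]\label{thm:main}
For every $\Lambda>0$ there is a constant $C=C(n,k,\Lambda)$ with the following property. If $v$ is admissible and $\int_{\Sn}v^q\dd\omega\le\Lambda$, then there are an integer $0\le\nu\le\Lambda/|\Sn|$ and $\zeta_1,\dots,\zeta_\nu\in\mathbb H^{n+1}$ such that
\[
\mathcal D(v;\zeta_1,\dots,\zeta_\nu)\le C\,\delta(v)\,.
\]
\end{theorem}

\begin{remarks}
\begin{enumerate}[(i)]
\item For each $\nu\ge1$, none of the terms in \eqref{eq:dist} admits a better rate; see Proposition \ref{prop:sharp}.
\item Volume is quantized with a linear error: $|\operatorname{vol}(g_v)-\nu|\Sn||\le C\delta(v)$. If $\delta(v)=0$, the interaction term forces $\nu=1$, and we recover Viaclovsky's theorem.
\item Apart from admissibility, no pointwise bound on the curvature is assumed. The constant $C$ comes from a compactness argument and is not explicit.
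\end{enumerate}
\end{remarks}

\subsection{Palais--Smale sequences}
The equation $p_k(v)=1$ is the Euler--Lagrange equation of
\[
\frac1{2k}E(v)-\frac1q\|v\|_q^q,\qquad\text{where}\quad E(v)=\int_{\Sn}p_k(v)\,v^q\dd\omega\,.
\]
The derivative of this functional has dual norm
\[
\Theta(v)=\sup_{\|\phi\|\le1}\Big|\int_{\Sn}\phi\,(p_k(v)-1)\,v^{q-1}\dd\omega\Big|\,.
\]
This norm can be small while the curvature oscillates with large amplitude. The decomposition nevertheless persists.

\begin{theorem}[Global compactness]\label{thm:PS}
Let $(v_j)$ be admissible and bounded in $L^q(\Sn)$, with $\Theta(v_j)\to0$. Then, along a subsequence, there are $\nu\ge0$ and $\zeta_{1,j},\dots,\zeta_{\nu,j}\in\mathbb H^{n+1}$ whose mutual distances tend to infinity, such that
\[
\Big\|v_j-\sum_{i=1}^\nu U_{\zeta_{i,j}}\Big\|\to0\,.
\]
\end{theorem}

We do not determine the optimal rate in terms of $\Theta$.

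\subsection{Some context and related works}

\subsubsection*{Stability of critical points}
For $k=1$, Ciraolo, Figalli and Maggi \cite{CFM} obtained a linear estimate in the dual norm near one bubble. Figalli and Glaudo \cite{FG} extended it to several bubbles for $n\le5$, and Deng, Sun and Wei \cite{DSW} found the optimal rates for $n\ge6$. For the $p$-Laplacian, see \cite{MeW,ACG} for global compactness and \cite{LZ} for sharp stability near one bubble.

\subsubsection*{The $\sigma_k$-curvature}
The sharp inequality between $E$ and the volume is due to Guan and Wang \cite{GW04}. Its stability was proved for $k=2$ on the sphere in \cite{FP}, and by Peteranderl \cite{P} for $2\le k<n/2$ on locally conformally flat manifolds. See also \cite{Wu} for Einstein backgrounds and \cite{KP} for $\mathbb S^3$. In all these works the energy is close to its extremal value. At higher energies, blow-up analysis rests on local estimates such as those of \cite{GW03,LL}. These require bounds on derivatives of the curvature, which we do not have.

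\subsubsection*{Sources of the method}
The two-step scheme is that of Bianchi and Egnell \cite{BE}. The idea of reducing compactness for $k\geq 2$ to the case $k=1$ is used for optimizing sequences in \cite{FP,KP}. We carry it out with Minkowski formulas, following Hsiung's argument for star-shaped hypersurfaces \cite{Hs}; see \cite{WWZ} for related formulas in spacetime. Our comparison principle is modelled on those for Monge--Amp\`ere and Hessian measures \cite{BT,TW}; for $\sigma_k$-curvature measures see \cite{MW}. Convexity properties of the set of admissible factors go back to \cite{V02}. Monotonicity of the Newton tensor along a path is used in \cite{P} to control the $W^{1,2k}$-norm, as it is in Lemma \ref{lem:mono}. The first integral for radial solutions is studied in \cite{CHY}.

\section{Proof strategy}

A M\"obius transformation $\Psi$ acts by $v\mapsto J_\Psi^{1/q}\,v\circ\Psi$. This action preserves admissibility, $E$, $\delta$ and $\|\cdot\|_q$. On bubbles it is transitive and given by isometries of $\mathbb H^{n+1}$. To work \emph{in the gauge of $\zeta$} means to apply a transformation that takes $U_\zeta$ to $1$.

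Constants implied by $\lesssim$ and $\simeq$ depend on $n$, $k$ and the number of bubbles. In statements about sequences they may depend on the sequence, but not on the index $j$, which we usually suppress.

\subsection{The two steps}

\begin{proposition}[Global-to-local reduction]\label{prop:global}
Let $(v_j)$ be admissible with $\|v_j\|_q^q\le\Lambda$ and $\delta(v_j)\to0$. Along a subsequence, there are $0\le\nu\le\Lambda/|\Sn|$ and $\zeta_{1,j},\dots,\zeta_{\nu,j}$ with
\begin{equation}\label{eq:qual}
d_{il}\to\infty\quad(i\ne l)\qquad\text{and}\qquad\Big\|v_j-\sum_iU_i\Big\|_q\to0\,.
\end{equation}
\end{proposition}

\begin{proposition}[Local bound]\label{prop:local}
Let $(v_j)$ be admissible with $\delta(v_j)\to0$, and assume \eqref{eq:qual}. After passing to a subsequence and moving each $\zeta_{i,j}$ by $o(1)$, we have $\mathcal D(v_j;\zeta_{1,j},\dots,\zeta_{\nu,j})\lesssim\delta(v_j)$.
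\end{proposition}

Both proofs replace cut-off functions by concave truncations of the quotient of two admissible functions. Such truncations preserve admissibility, so that each bubble can be cut out and studied as a bounded function on the whole sphere. Section \ref{sec:comp} develops this tool. Proposition \ref{prop:global} is proved in Section \ref{sec:global}, and Proposition \ref{prop:local} in Sections \ref{sec:one} and \ref{sec:local}. The last two sections treat Theorem \ref{thm:PS} and optimality.

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If the theorem fails, there are admissible $v_j$ of volume at most $\Lambda$ with $\mathcal D>j\,\delta(v_j)$ for every allowed choice of bubbles. Take $\nu=0$. Lemma \ref{lem:size} below and the bound $E(v_j)\le\Lambda+\delta(v_j)$ give $\mathcal D\lesssim\Lambda+\delta(v_j)$. Hence $\delta(v_j)\to0$, and the two propositions yield a contradiction.
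\end{proof}

\section{Comparison of admissible functions}\label{sec:comp}

Let $\Gamma$ be the set of symmetric matrices with eigenvalues in the closure of $\Gamma_k^+$, and let $T(A)=\partial\sigma_k/\partial A$ be the Newton tensor. We use the following standard facts; see \cite{CNS,V02}. The set $\Gamma$ is a convex cone containing the nonnegative matrices, and $\sigma_k^{1/k}$ is concave on it. For $A\in\Gamma$ and a unit vector $e$, we have $T(A)(e,e)=\sigma_{k-1}(A|_{e^\perp})$, and $A|_{e^\perp}$ has eigenvalues in the closure of $\Gamma_{k-1}^+$. It follows that
\begin{equation}\label{eq:garding}
\sigma_k(A+B)\ge\sigma_k(A),\qquad T(A+B)\ge T(A)\ge0\qquad(A,B\in\Gamma).
\end{equation}

The endomorphism $A_v=g_*^{-1}A_{g_v}$ is given by
\[
A_v=\frac12I-\frac1a\Big(\frac{\nabla^2v}v+K\Big(\frac{\nabla v}v\Big)\Big),\qquad K(\xi)=\frac{k|\xi|^2I-n\,\xi\otimes\xi}{n-2k}\,.
\]
For $1\le l\le k$, the quantity $\sigma_l(K(\xi))$ is a positive multiple of $(k-l)|\xi|^{2l}$. Thus $K(\xi)\in\Gamma$ and $\sigma_k(K(\xi))=0$. Moreover, for some $c>0$,
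\begin{equation}\label{eq:K}
T(K(\xi))(\xi,\xi)=c|\xi|^{2k},\qquad\sigma_k(\alpha K(\xi)+b\,\xi\otimes\xi)=c\,\alpha^{k-1}b\,|\xi|^{2k}.
\end{equation}

With $c_0=2^k/\binom nk$, we define the curvature measure
\[
\dd\mu_v=p_k(v)v^q\dd\omega=c_0v^{2k}\sigma_k(A_v)\dd\omega\,.
\]
It is $2k$-homogeneous in $v$ and has total mass $E(v)$. The Newton tensors of a locally conformally flat metric are divergence free \cite{V00}. Hence, for smooth families $v_t>0$ and $h_t$, with $\phi=\partial_t\log v_t$,
\begin{equation}\label{eq:var}
\frac{\mathrm d}{\mathrm dt}\int h\dd\mu_{v_t}=\int(\partial_th+2kh\phi)\dd\mu_{v_t}+\frac{c_0}a\int v_t^{2k}\,T(A_{v_t})(\nabla h,\nabla\phi)\dd\omega\,.
\end{equation}
In particular, $\frac{\mathrm d}{\mathrm dt}E(v_t)=2k\int\phi\dd\mu_{v_t}$.

\begin{lemma}\label{lem:super}
Let $v,V$ be admissible, and let $\Phi:(0,\infty)\to(0,\infty)$ be smooth, concave and nondecreasing. Put $s=v/V$, $\xi=\nabla\log s$ and $\theta=s\Phi'(s)/\Phi(s)\in[0,1]$. Then $z=V\Phi(s)$ is admissible, and
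\begin{equation}\label{eq:super}
A_z=\theta A_v+(1-\theta)A_V+\frac1a\Big(\theta(1-\theta)K(\xi)-\frac{s^2\Phi''(s)}{\Phi(s)}\,\xi\otimes\xi\Big).
\end{equation}
In particular, $v+V$ is admissible and $\mu_{v+V}\ge\mu_v$. If $V\le v$, then
\begin{equation}\label{eq:Emono}
0\le\int(1-V/v)\dd\mu_v\le\tfrac32\big(E(v)-E(V)\big).
\end{equation}
\end{lemma}

\begin{proof}
We have
\[
\frac{\nabla z}z=\theta\frac{\nabla v}v+(1-\theta)\frac{\nabla V}V,\qquad\frac{\nabla^2z}z=\theta\frac{\nabla^2v}v+(1-\theta)\frac{\nabla^2V}V+\frac{s^2\Phi''}\Phi\,\xi\otimes\xi\,.
\]
Since $K$ is quadratic, \eqref{eq:super} follows, and admissibility with it. For $z=v+V$ we have $\theta=v/z$, so $z^{2k}\sigma_k(A_z)\ge z^kv^k\sigma_k(A_v)\geq v^{2k}\sigma_k(A_v)$.

If $V\le v$, the path $y_t=(1-t)V+tv$ satisfies $\mu_{y_t}\ge t^{2k}\mu_v$ and $\partial_t\log y_t\ge1-V/v$. Integrating the derivative of $E(y_t)$ gives \eqref{eq:Emono}.
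\end{proof}

Fix a smooth function $\chi$ with $\chi=1$ on $(-\infty,0]$, $\chi=0$ on $[1,\infty)$, and $\chi'<0$ in between. For $0<h\le1$ set
\[
\Phi_h(s)=\int_0^s\chi\big((\rho-1)/h\big)\dd\rho\,,\qquad v\sqcap V=V\Phi_1(v/V)\,.
\]
The function $v\sqcap V$ is an admissible substitute for the minimum. It is nondecreasing in $V$ and satisfies
\[
\min\{v,V\}\le v\sqcap V\le\min\{v,2V\}.
\]
At every point of $\{v\le V\}$ it agrees with $v$ to second order. Since $E(v\sqcap V)\le E(v)$, we obtain
\begin{equation}\label{eq:trunc}
\mu_{v\sqcap V}(\{v>V\})\le\mu_v(\{v>V\})\,.
\end{equation}

\begin{lemma}[Comparison principle]\label{lem:comp}
There is $c=c(n,k)>0$ such that, for all admissible $v,V$,
\[
\mu_V(\{v>V\})+c\int_{\{v>V\}}V^{2k}|\nabla(v/V)|^{2k}\dd\omega\le\mu_v(\{v>V\})\,.
\]
\end{lemma}

\begin{proof}
Let $s=v/V$ and $z_t=tV\Phi_h(s/t)$ for $t\ge1$. Then $z_t=v$ for large $t$. Moreover, $z_1=v$ on $\{s\le1\}$, and $z_1$ is a constant multiple of $V$, with factor at least $1$, on $\{s>1+h\}$. As $t\,\partial_t\log z_t=1-\theta$, we find
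\[
2k\int_1^\infty\!\!\int(1-\theta)\dd\mu_{z_t}\frac{\mathrm dt}t=E(v)-E(z_1)\le\mu_v(\{s>1\})-\mu_V(\{s>1+h\})\,.
\]
Suppose that $s/t\in[1+h/3,1+2h/3]$. Then $\theta$ and $1-\theta$ are bounded below independently of $h$, we have $z_t\ge v/2$, and the coefficient of $\xi\otimes\xi$ in \eqref{eq:super} is $\gtrsim1/h$. By \eqref{eq:garding} and \eqref{eq:K}, the density of $(1-\theta)\mu_{z_t}$ is then $\gtrsim h^{-1}v^{2k}|\xi|^{2k}$.

At a point with $s>1+h$, these values of $t$ form a subset of $[1,\infty)$ of $\mathrm dt/t$-measure $\gtrsim h$. Hence the left side above is $\gtrsim\int_{\{s>1+h\}}v^{2k}|\xi|^{2k}\dd\omega$. Since $v|\xi|=V|\nabla s|$, the claim follows as $h\to0$.
\end{proof}

We shall often pass to the Yamabe parametrization. With
\[
\gamma=\frac{n-2}{2a},\qquad\beta=\frac{n+2}{n-2},\qquad L=1-\frac4{n(n-2)}\Delta\,,
\]
the function $\psi=v^\gamma$ satisfies $L\psi=p_1(v)\psi^\beta$.

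\begin{lemma}\label{lem:size}
Every admissible $v$ satisfies $\|v\|^{2k}\lesssim E(v)$ and $\min v^\gamma\gtrsim\int v^\gamma\dd\omega$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:comp} with constant $V=t$ bounds $\|\nabla v\|_{2k}^{2k}$ and $t^{2k}|\{v>t\}|$ by a multiple of $E(v)$. This controls a median of $v$, and Poincar\'e's inequality gives the first claim. For the second, $L\psi>0$ and the Green function of $L$ has a positive lower bound. Therefore $\psi\gtrsim\int L\psi=\int\psi$.
\end{proof}

\begin{lemma}\label{lem:mono}
For admissible $v,z$, put
\[
D(v,z)=\int\frac{v-z}v\dd\mu_v-\int\frac{v-z}z\dd\mu_z\,.
\]
Then
\[
D(v,z)\gtrsim\int\Big(\frac{v-z}{v+z}\Big)^2\dd(\mu_v+\mu_z)+\int(v+z)^{2k}\Big|\nabla\log\frac vz\Big|^{2k}\dd\omega\,.
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:var} to $y_t=(1-t)z+tv$ with $h=\phi=(v-z)/y_t$. This gives
\[
D(v,z)=\int_0^1\Big((2k-1)\int\phi^2\dd\mu_{y_t}+\frac{c_0}a\int y_t^{2k}\,T(A_{y_t})(\nabla\phi,\nabla\phi)\dd\omega\Big)\dd t\,.
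\]
The first term yields the first integral in the claim, because $\mu_{y_t}$ dominates both $t^{2k}\mu_v$ and $(1-t)^{2k}\mu_z$.

Next, $\nabla\phi=vz\,y_t^{-2}\,\nabla\log(v/z)$. By \eqref{eq:super}, \eqref{eq:garding} and \eqref{eq:K}, the times $t\in[1/3,2/3]$ in the second term control the gradient integral over $\{1/2\le v/z\le2\}$. On $\{v>2z\}$, Lemma \ref{lem:comp} bounds the gradient integral by a multiple of $\mu_v(\{v>2z\})$, which is already under control. The set $\{z>2v\}$ is symmetric.
\end{proof}

The case $\nu=1$ of the next lemma shows that M\"obius transformations change $\|\cdot\|$ only by bounded factors. For $k=2$ this is \cite[Lemma 6]{FP}.

\begin{lemma}\label{lem:hardy}
If $V=U_1+\dots+U_\nu$ is a sum of bubbles and $F$ is Lipschitz, then
\[
\|FV\|^{2k}\simeq\int\big(V^{2k}|\nabla F|^{2k}+V^q|F|^{2k}\big)\dd\omega\,.
\]
\end{lemma}

\begin{proof}
Write $U_i^{-1/a}=w=\cosh d-\sinh d\cos\vartheta_i$, where $d\geq0$ and $\vartheta_i$ is the distance to a point of $\Sn$. Then $|\nabla w|^2+w^2+1=2w\cosh d$ and $w\gtrsim\vartheta_i^2\cosh d$. Consequently,
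\[
|\nabla\log U_i|+U_i^{1/a}\lesssim\vartheta_i^{-1}.
\]
Since $q-2k=2k/a$, the right side of the claim is at most a multiple of
\[
\int\Big(|\nabla(FV)|^{2k}+|FV|^{2k}\sum_i\vartheta_i^{-2k}\Big)\dd\omega\,.
\]
As $2k<n$, Hardy's inequality bounds this by a multiple of $\|FV\|^{2k}$.

For $\nu=1$, the right side of the claim is the $2k$-th power of the $W^{1,2k}$-norm of $F$ in the round metric $g_{U_1}$. Exchanging the two round metrics gives the reverse inequality. For general $\nu$ it follows from $\|FV\|\le\sum_i\|FU_i\|$.
\end{proof}

\begin{lemma}\label{lem:neck}
Let $z$ be admissible with $z\le C\min\{U_i,U_l\}$ on a measurable set $N$. Then, with constants depending also on $C$,
\[
\mu_z(N)+\int_N(|\nabla z|^{2k}+z^{2k})\dd\omega\lesssim m_{il},\qquad\int_Nz^q\dd\omega\lesssim m_{il}^{q/(2k)}.
\]
\end{lemma}

\begin{proof}
The midpoint $\zeta$ of $\zeta_i$ and $\zeta_l$ satisfies $\zeta_i+\zeta_l=2\cosh(d_{il}/2)\,\zeta$. Hence $\min\{U_i,U_l\}\le W:=m_{il}^{1/(2k)}U_\zeta$. The function $z\sqcap CW$ agrees with $z$ to second order on $N$. By \eqref{eq:Emono}, its energy is at most $E(2CW)\simeq m_{il}$. Now apply Lemma \ref{lem:size} and Sobolev's inequality.
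\end{proof}

We also need a theorem of Solimini \cite[Theorem 1]{So}. It states that a bounded sequence in $\dot W^{1,2k}(\R^n)$ tends to zero in $L^q$ if, for every sequence of translations and norm-preserving dilations, the transformed sequence tends weakly to zero. By Hardy's inequality, the stereographic transform $r\mapsto(2/(1+|x|^2))^a\,r$ is bounded from $W^{1,2k}(\Sn)$ to $\dot W^{1,2k}(\R^n)$. Translations and dilations are M\"obius transformations, so we obtain the following.

\begin{lemma}\label{lem:cocompact}
If $(r_j)$ is bounded in $W^{1,2k}(\Sn)$ and tends to zero in measure in every sequence of gauges, then $\|r_j\|_q\to0$.
\end{lemma}

\section{Global-to-local reduction}\label{sec:global}

We begin with the inequality that transfers information from $p_k$ to the scalar curvature.

\begin{lemma}\label{lem:mink}
Let $z$ be admissible, $u=z^{1/a}$ and $p_l=p_l(z)$. Let $\ell=1$, or $\ell=1-\omega\cdot\omega_*$ with $\omega_*\in\Sn$. Then
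\begin{align*}
\int|p_1-1|\,\ell\,u^{n+1}\dd\omega\le{}&\int|p_k-1|\,\ell\,u^{n+1}\dd\omega\\
&+2\int(1-p_k)_+\big(1+|\nabla\log u|^2\big)u^{n-1}\dd\omega\,.
\end{align*}
\end{lemma}

\begin{proof}
Let $g=g_z$. First take $\ell=\alpha+b\cdot\omega$ with $\alpha>|b|$, and put $f=u\ell$. The metric $f^{-2}g=\ell^{-2}g_*$ has constant curvature $\alpha^2-|b|^2$. The transformation law of the Schouten tensor therefore reads
\[
2\nabla_g^2f+2fA_g=P_\ell\,g,\qquad P_\ell=\frac{\alpha^2-|b|^2+|\nabla f|_g^2}f>0\,.
\]
The left side is linear in $\ell$, and hence so is $P_\ell$. By continuity, the identity holds for the functions $\ell$ in the statement, with
\[
0\le P_\ell\le2P_1=2(1+|\nabla\log u|^2)/u\,.
\]
Contracting with the divergence-free Newton tensors gives the Minkowski formulas
\[
\int p_lf\dd\mathrm{vol}_g=\int p_{l-1}P_\ell\dd\mathrm{vol}_g\,,\qquad p_0=1\,.
\]
The cases $l=1$ and $l=k$ combine to
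\[
\int(p_1-1)f\dd\mathrm{vol}_g=\int(p_k-1)f\dd\mathrm{vol}_g+\int(1-p_{k-1})P_\ell\dd\mathrm{vol}_g\,.
\]
Maclaurin's inequalities $p_l\ge p_k^{l/k}$ imply
\begin{equation}\label{eq:mac}
(1-p_l)_+\le(1-p_k)_+\qquad(1\le l\le k).
\end{equation}
It remains to use $|x|=x+2(-x)_+$ for $x=p_1-1$ and $x=p_k-1$.
\end{proof}

The next lemma identifies weak limits without any regularity theory for the fully nonlinear equation.

\begin{lemma}\label{lem:limit}
Let $(v_j)$ be admissible and bounded in $L^q$, with $\delta(v_j)\to0$. Then a subsequence converges almost everywhere, either to $0$ or to a bubble.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:size}, $(v_j)$ is bounded in $W^{1,2k}$. So we may assume that $v_j\to v\in L^q$ almost everywhere. Suppose that $v\ne0$. The same lemma and Fatou's lemma give $v_j\ge c>0$.

\emph{Step 1. Integrability of the limit.} For $\tau>0$ let
\[
z_{j,\tau}=v_j\sqcap\tau,\qquad G_j(\tau)=\mu_{z_{j,\tau}}(\{v_j>\tau\}),
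\]
so that $E(z_{j,\tau})=\mu_{v_j}(\{v_j\le\tau\})+G_j(\tau)$. On $\{v_j>4\tau\}$ we have $z_{j,\tau}\le z_{j,4\tau}/2$. Hence \eqref{eq:Emono} gives $G_j(4\tau)\le3(E(z_{j,4\tau})-E(z_{j,\tau}))$, that is,
\[
G_j(\tau)\le\tfrac23G_j(4\tau)+\mu_{v_j}(\{\tau<v_j\le4\tau\})\,.
\]
For $l\geq0$ define $B_l=\sup_{i\ge l}4^{iq}|\{v\ge4^i\}|$. These numbers tend to $0$ because $v\in L^q$. We iterate the last inequality, noting that $G_j(\tau)=0$ for large $\tau$. Since $\delta(v_j)\to0$ and $E(v_j)$ is bounded, we obtain
\begin{equation}\label{eq:G}
\limsup_{j\to\infty}\Big(G_j(\tau)+\mu_{v_j}(\{\tau<v_j\le4\tau\})+\tau^q|\{v_j>\tau\}|\Big)\lesssim B_l\,,\qquad\tau=4^l,
\end{equation}
uniformly in $l$.

Apply Lemma \ref{lem:comp} to $z_{j,4\tau}$ and the constant $\tau$. Together with \eqref{eq:G} for $\tau$ and $4\tau$, it gives $\limsup_j\|(z_{j,4\tau}-\tau)_+\|^{2k}\lesssim B_l$. Sobolev's inequality now yields $\tau^q|\{v\ge4\tau\}|\lesssim B_l^{q/(2k)}$, and thus
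\[
B_{l+1}\lesssim B_l^{q/(2k)}.
\]
Since $q>2k$, the numbers $B_l$ decay faster than any exponential. In particular, $v\in L^p$ for all $p<\infty$.

\emph{Step 2. The equation of the limit.} Let $\tau=4^l$ and $z=z_{j,\tau}$. Then $\min\{c,1\}\le z\le2\tau$, and $\|z\|$ is bounded independently of $j$ and $l$. Since $p_k(z)=p_k(v_j)$ on $\{v_j\le\tau\}$, estimate \eqref{eq:G} gives
\[
\limsup_{j\to\infty}\delta(z)\lesssim B_l\,.
\]
Use Lemma \ref{lem:mink} with $\ell=1$. As $(1-p_k)_+\le1$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
\int(1-p_k(z))_+|\nabla z|^2\dd\omega\le\Big(\int(1-p_k(z))_+\dd\omega\Big)^{1-\frac1k}\|\nabla z\|_{2k}^2\,.
\end{equation}
We conclude that, for some $N=N(n,k)$,
\[
\limsup_{j\to\infty}\|Lz^\gamma-z^{\gamma\beta}\|_1\lesssim\tau^NB_l^{1-1/k}.
\]
The right side tends to $0$ as $l\to\infty$. Letting first $j\to\infty$ and then $l\to\infty$, we find that $\psi=v^\gamma$ solves $L\psi=\psi^\beta$ in the sense of distributions. As $\psi$ is bounded below and lies in every $L^p$, it is smooth. By Obata's theorem \cite{Ob}, $v$ is a bubble.
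\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:global}]
Call a sequence $(\zeta_j)$ a \emph{centre} if $v_j\to1$ in measure in the gauge of $\zeta_j$. If the distance of $\zeta_j$ and $\tilde\zeta_j$ tends to infinity, then $U_{\tilde\zeta_j}\to0$ in measure in the gauge of $\zeta_j$.

Consider $\nu$ centres whose mutual distances tend to infinity. Each of the disjoint sets $\{U_i>\max_{l\ne i}U_l\}$ carries $g_{v_j}$-volume at least $|\Sn|-o(1)$. Hence $\nu\le\Lambda/|\Sn|$. Choose a subsequence and such a family of centres with $\nu$ maximal, and put $r_j=v_j-\sum_iU_i$. This sequence is bounded in $W^{1,2k}$.

Let $(\zeta_j)$ be arbitrary. We claim that $r_j\to0$ in measure in the gauge of $\zeta_j$, and may pass to subsequences to prove it. If $\zeta_j$ stays at bounded distance from one of the chosen centres, the claim is clear. If it diverges from all of them, then every $U_i$ tends to zero in this gauge. So does $v_j$, since otherwise Lemma \ref{lem:limit} would produce a further centre. Lemma \ref{lem:cocompact} completes the proof.
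\end{proof}

\section{Analysis near one bubble}\label{sec:one}

In this section, $(z_j)$ is a sequence of admissible functions with
\begin{equation}\label{eq:one}
C^{-1}\le z_j\le C,\qquad z_j\to1\ \text{in measure},\qquad\int\omega\,z_j^q\dd\omega=0\,.
\end{equation}
We write $p_l=p_l(z_j)$. The first lemma contains a linear estimate. It also shows that excess curvature concentrated at a single point is not seen at first order.

\begin{lemma}\label{lem:lin}
\begin{enumerate}[\upshape(a)]
\item For large $j$, we have $\|z_j-1\|_{W^{1,1}}+\|z_j-1\|^{2k}\lesssim\delta(z_j)$.
\item Suppose that $\delta(z_j)\lesssim m_j$ for some $m_j>0$, and that for some $\omega_j\in\Sn$,
\[
\int(1-p_k)_+\dd\omega+\int|p_k-1|(1-\omega\cdot\omega_j)\dd\omega=o(m_j)\,.
\]
Then $\|z_j-1\|_{W^{1,1}}=o(m_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $r=z^\gamma-1$ and $e=(p_1-1)z^{\gamma\beta}$. The scalar curvature equation and the barycentre condition in \eqref{eq:one} give
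\begin{equation}\label{eq:lin}
-\frac4{n(n-2)}(\Delta+n)r=e+O(r^2),\qquad\int r\,\omega\dd\omega=O(\|r\|_2^2)\,.
\end{equation}
The kernel of $\Delta+n$ is spanned by the coordinate functions. On its complement, the Green operator maps $L^1$ to $W^{1,1}$. Hence $\|r\|_{W^{1,1}}\lesssim\|e\|_1+\|r\|_2^2$. By \eqref{eq:one},
\[
\|r\|_2^2\le\|r\|_{n/(n-1)}\|r\|_n=o(\|r\|_{W^{1,1}})\,,
\]
so that
\begin{equation}\label{eq:re}
\|r\|_{W^{1,1}}\lesssim\|e\|_1,\qquad\|r\|_2^2=o(\|e\|_1)\,.
\end{equation}
Lemma \ref{lem:mono} for the pair $(z,1)$ yields
\[
\|\nabla z\|_{2k}^{2k}\lesssim\delta(z)+\int(z-1)(z^{q-1}-1)\dd\omega\lesssim\delta(z)+o(\|e\|_1)\,.
\]
We have $(1-p_k)_+|\nabla z|^2\le(1-p_k)_++|\nabla z|^{2k}$. Thus Lemma \ref{lem:mink} with $\ell=1$ gives
\[
\|e\|_1\lesssim\delta(z)+\|\nabla z\|_{2k}^{2k}\lesssim\delta(z)+o(\|e\|_1)\,.
\]
Therefore $\|e\|_1\lesssim\delta(z)$. Since $z$ is bounded above and below, (a) follows.

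For (b), use Lemma \ref{lem:mink} with $\ell=1-\omega\cdot\omega_j$. By \eqref{eq:holder} and (a), its right side is $o(m_j)$, and so
\[
\int|e|(1-\omega\cdot\omega_j)\dd\omega=o(m_j)\,.
\]
Testing \eqref{eq:lin} with $\omega\cdot\omega_j$ gives $\int e\,\omega\cdot\omega_j\dd\omega=O(\|r\|_2^2)=o(m_j)$. Adding the two relations, we get $\int e\dd\omega=o(m_j)$. By \eqref{eq:mac}, the negative part of $e$ also has integral $o(m_j)$. Hence $\|e\|_1=o(m_j)$, and \eqref{eq:re} proves (b).
\end{proof}

The second lemma goes in the opposite direction: a neck of radius $\epsilon$ is always seen at order $\epsilon^{n-2k}$.

\begin{lemma}\label{lem:ode}
Suppose that $z_j\ge2$ on a geodesic sphere of radius $\epsilon_j\to0$. Then
\[
\|z_j-1\|_{W^{1,1}}+\int(1-p_k)_+\dd\omega\gtrsim\epsilon_j^{n-2k}\qquad\text{for large }j.
\]
\end{lemma}

\begin{proof}
Put $m=\epsilon^{n-2k}$. Suppose that the left side is $o(m)$ along a subsequence.

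\emph{Step 1. Averaging.} Let $w=z^{-1/a}$, and let $\bar w$ be its average over the rotations that fix the centre of the geodesic sphere. We have
\[
2g_z^{-1}A_{g_z}=wM[w],\qquad M[w]=wI+2\nabla^2w-\frac{|\nabla w|^2}wI\,.
\]
The map $(w,\xi)\mapsto|\xi|^2/w$ is convex and $\sigma_k^{1/k}$ is concave. Hence $\bar w^{-a}$ is admissible. Moreover, its curvature $\bar p=p_k(\bar w^{-a})$ is such that $\bar p^{1/k}/\bar w$ is at least the average of $p_k^{1/k}/w$. The average of $1/w$ is at least $1/\bar w$, and $w\simeq1$. Therefore
\begin{equation}\label{eq:pbar}
\int(1-\bar p)_+\dd\omega\lesssim\int(1-p_k)_+\dd\omega=o(m)\,.
\end{equation}

\emph{Step 2. A differential inequality.} Let $\vartheta$ be the distance to the centre and $t=\log\tan(\vartheta/2)$. Then
\[
\bar w^{-2}g_*=R^2(\mathrm dt^2+g_{\mathbb S^{n-1}}),\qquad R=\frac1{\bar w\cosh t}\,.
\]
Let $t_0=\log\tan(\epsilon/2)$, so that $\bar w(t_0)\le2^{-1/a}$. By the trace inequality in $W^{1,1}$, we have $\bar w(t)=1+o(m)$ for each fixed $t$.

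Put $y=R'/R$. Twice the Schouten tensor has the tangential eigenvalue $\lambda=(1-y^2)/R^2$, which is positive because $k\ge2$. Its radial eigenvalue $\lambda_r$ satisfies $\lambda'=y(\lambda_r-\lambda)$. Since $n\bar p=\lambda^{k-1}((n-k)\lambda+k\lambda_r)$, we obtain
\begin{equation}\label{eq:ham}
\big(R^n(\lambda^k-1)\big)'=(\bar p-1)(R^n)'\,.
\end{equation}
Consider the $C^1$-function
\[
H=R^{n-2k}(1-y_+^2)^k-R^n\qquad\text{on }[t_0,0].
\]
On this interval $R\simeq e^t$, and in particular $R^{n-2k}\gtrsim m$. Where $y>0$, identity \eqref{eq:ham} gives $H'\ge-nR^n(1-\bar p)_+$.

Where $y\le0$, we have $H=h(R)$ with $h(R)=R^{n-2k}-R^n$, and $H'=h'(R)Ry$. If $h'(R)\ge0$, then $h(R)\ge\frac{2k}nR^{n-2k}\ge c_1m$ for some $c_1>0$. If $h'(R)<0$, then $H'\ge0$. Altogether,
\[
H'\ge-nR^n(1-\bar p)_+\qquad\text{wherever }H<c_1m\,.
\]
Now $H(0)\le h(R(0))=o(m)$. Integrating backwards from $0$ and using \eqref{eq:pbar}, we find $H\le o(m)$ uniformly on $[t_0,0]$.

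\emph{Step 3. Conclusion.} The last bound implies
\[
1-y_+^2\le o(1)\,e^{-2a(t-t_0)}+Ce^{2t}\qquad\text{on }[t_0,0].
\]
Fix a large number $b$. On $[t_0,-b]$ the right side is less than $1$, so $y>0$. There we have
\[
(\log\bar w)'=-\tanh t-y\le1-y\le1-y_+^2\,.
\]
Integration gives $a^{-1}\log2\le Ce^{-2b}+o(1)$, which is false for large $b$.
\end{proof}

\section{Local bound}\label{sec:local}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Write $\delta=\delta(v)$. If $\nu=0$, Lemma \ref{lem:size} gives $\|v\|^{2k}\lesssim\delta+\|v\|_q^q$. Since $\|v\|_q^q=o(\|v\|^{2k})$, the claim follows.

Let $\nu\ge1$ and $V=\sum_iU_i$. Put $m=\max_{i<l}m_{il}$, with $m=0$ if $\nu=1$. By \eqref{eq:qual}, $v\to1$ in measure in the gauge of each $\zeta_i$. Lemma \ref{lem:size} in that gauge shows that $v\gtrsim U_i$.

\emph{Step 1. Truncation by the sum of the bubbles.} Put $s=v/V$ and $Y(\tau)=\int_{\{s>\tau\}}v^q\dd\omega$. For $\tau\in[3/2,2]$, Lemma \ref{lem:hardy} and Lemma \ref{lem:comp}, applied to $v$ and $\tau V$, give
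\begin{equation}\label{eq:tail}
\|(v-\tau V)_+\|^{2k}\lesssim\int_{\{s>\tau\}}\big(V^{2k}|\nabla s|^{2k}+v^q\big)\dd\omega\lesssim\delta+Y(\tau)\,.
\end{equation}
By Sobolev's inequality,
\[
Y(\tau+h)\lesssim h^{-q}\big(\delta+Y(\tau)\big)^{q/(2k)}\qquad\text{for }3/2\le\tau<\tau+h\le2\,.
\]
Moreover, $Y(3/2)\to0$ by \eqref{eq:qual}.

We claim that $Y(2)\le\delta$ for large $j$. Otherwise the numbers $Y_l=Y(2-2^{-l-1})$ all exceed $\delta$, and therefore satisfy $Y_{l+1}\lesssim2^{lq}Y_l^{q/(2k)}$. Since $Y_0$ is small, De Giorgi's iteration gives $Y_l\to0$. Then $Y(2)=0$, a contradiction.

Set $\hat v=v\sqcap2V$. Then $v-\hat v=VF(s)$, where $F=0$ on $[0,2]$ and $0\le F'\le1$. Lemma \ref{lem:hardy}, \eqref{eq:tail} and \eqref{eq:trunc} yield
\begin{equation}\label{eq:hat}
\|v-\hat v\|^{2k}+\|v^q-\hat v^q\|_1+\delta(\hat v)\lesssim\delta\,.
\end{equation}
In addition, $U_l\lesssim\hat v\le4V$ for every $l$.

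\emph{Step 2. Cutting out one bubble.} Define
\[
z_i=\hat v\sqcap4\nu U_i,\qquad N_{il}=\{U_l>U_i\},\qquad\Omega_i=\Sn\setminus\bigcup_{l\neq i}N_{il}\,.
\]
The sets $\Omega_i$ partition $\Sn$ up to a null set. On $\Omega_i$ we have $\hat v\le4\nu U_i$, so $z_i$ agrees with $\hat v$ to second order there. On $N_{il}$ we have $z_i\le8\nu\min\{U_i,U_l\}$, and Lemma \ref{lem:neck} gives
\begin{equation}\label{eq:Nil}
\mu_{z_i}(N_{il})+\int_{N_{il}}(|\nabla z_i|^{2k}+z_i^{2k})\dd\omega\lesssim m_{il},\qquad\int_{N_{il}}z_i^q\dd\omega=o(m_{il})\,.
\end{equation}
In particular, $\delta(z_i)\lesssim\delta+m$. Since $\Omega_l\subset N_{il}$ up to a null set for $l\ne i$, we also get
\begin{equation}\label{eq:glue}
\Big\|\hat v-\sum_iz_i\Big\|^{2k}+\Big\|\hat v^q-\sum_iz_i^q\Big\|_1\lesssim m\,.
\end{equation}

In the gauge of $\zeta_i$, the function $z_i$ is bounded above and below and tends to $1$ in measure. By Hersch's balancing argument \cite{He}, there is a gauge in which the measure $z_i^q\dd\omega$ has barycentre $0$. The corresponding point of $\mathbb H^{n+1}$ has distance $o(1)$ from $\zeta_i$, because $z_i^q\dd\omega\to\mathrm d\omega$ in total variation in the gauge of $\zeta_i$.

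We replace each $\zeta_i$ by this point, keeping $z_i$, $N_{il}$ and $\Omega_i$ as they are. This changes $U_i$ and $m_{il}$ by factors $1+o(1)$. Now $z_i$ satisfies \eqref{eq:one} in the gauge of $\zeta_i$. Lemmas \ref{lem:lin}(a) and \ref{lem:hardy} give
\[
\|z_i-U_i\|^{2k}+\|z_i^q-U_i^q\|_1\lesssim\delta+m\,.
\]
Together with \eqref{eq:hat} and \eqref{eq:glue}, this proves $\mathcal D\lesssim\delta+m$.

\emph{Step 3. The interactions.} It remains to show that $m\lesssim\delta$. Suppose instead that $\nu\ge2$ and $\delta=o(m)$ along a subsequence. We may assume that every ratio $m_{il}/m$ converges. Call a pair $\{i,l\}$ \emph{dominant} if the limit is positive.

Among the indices that belong to a dominant pair, fix one and call it $o$. Let $i$ be one of these indices that maximizes $d_{oi}$; along a subsequence it does not depend on $j$. Let $\{i,l\}$ be dominant, and let $\alpha$ be the angle at $\zeta_i$ between $\zeta_o$ and $\zeta_l$. The hyperbolic law of cosines gives
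\[
\sinh d_{oi}\,\sinh d_{il}\,(1-\cos\alpha)\le\cosh d_{ol}\le\cosh d_{oi}\,,
\]
so $\alpha\to0$. In other words, all dominant partners of $\zeta_i$ lie asymptotically in one direction.

We work in the gauge of $\zeta_i$, and denote by $\omega_*\in\Sn$ the direction of $\zeta_o$. If $\vartheta_l$ is the distance on $\Sn$ to the direction of $\zeta_l$, then
\begin{equation}\label{eq:Ul}
U_l^{-1/a}=e^{-d_{il}}+\sinh d_{il}\,(1-\cos\vartheta_l)\,.
\end{equation}
As $N_{il}\subset\{U_l>1/2\}$, we see that $1-\omega\cdot\omega_*\to0$ uniformly on $N_{il}$ if $\{i,l\}$ is dominant. For the other $l$ we have $m_{il}=o(m)$. Hence \eqref{eq:hat} and \eqref{eq:Nil} give
\[
\int(1-p_k(z_i))_+\dd\omega+\int|p_k(z_i)-1|(1-\omega\cdot\omega_*)\dd\omega=o(m)\,.
\]
By Lemma \ref{lem:lin}(b), $\|z_i-1\|_{W^{1,1}}=o(m)$.

Finally, fix a dominant pair $\{i,l\}$. We have $z_i\ge\min\{cU_l,2\}$ for some $c>0$. By \eqref{eq:Ul}, it follows that $z_i\ge2$ on the geodesic sphere $\{\vartheta_l=\epsilon\}$, where $\epsilon=c'e^{-d_{il}/2}$ and $c'>0$ is a small constant. Since $\epsilon^{n-2k}\simeq m$, this contradicts Lemma \ref{lem:ode}.
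\end{proof}

\section{Palais--Smale sequences}

We use an existence theorem of Viaclovsky \cite[Theorem 1 and Section 2]{V02}, in the following special case. If $f>0$ is smooth on $\Sn$ and $b>0$, then the equation
\[
\sigma_k^{1/k}\Big(\tfrac12g_*+\nabla^2\phi+\mathrm d\phi\otimes\mathrm d\phi-\tfrac12|\nabla\phi|^2g_*\Big)=fe^{b\phi}
\]
has a smooth solution for which $e^{-2\phi}g_*$ is $k$-admissible. This allows us to replace a Palais--Smale sequence by one to which Theorem \ref{thm:main} applies.

\begin{proof}[Proof of Theorem \ref{thm:PS}]
We have $E(v)\le\|v\|_q^q+\Theta(v)\|v\|$. By Lemma \ref{lem:size}, $E(v)$ and $\|v\|$ are therefore bounded. Viaclovsky's theorem with $b=a(2k-1)/k$ provides an admissible $z=e^{-a\phi}$ with
\[
\dd\mu_z=z\,v^{q-1}\dd\omega\,.
\]
Since $\|z\|^{2k}\lesssim E(z)\lesssim\|z\|_q$, the norm $\|z\|$ is bounded as well. Consequently,
\[
D(v,z)=\int(v-z)(p_k(v)-1)v^{q-1}\dd\omega\to0\,.
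\]

Fix $\epsilon>0$. By Lemma \ref{lem:mono}, $\mu_v(\{v>(1+\epsilon)z\})\to0$. In any sequence of gauges, apply Lemma \ref{lem:comp} to $v$ and $W=(1+\epsilon)z+\epsilon$. Since $\dd\mu_W\ge\epsilon^{2k}\dd\omega$, we get $|\{v>W\}|\to0$. The same holds with $v$ and $z$ exchanged. As $\epsilon$ is arbitrary and both sequences are bounded in $L^q$, we conclude that $v-z\to0$ in measure in every sequence of gauges. Lemma \ref{lem:cocompact} gives $\|v-z\|_q\to0$, and hence
\[
\delta(z)=\int z\,|v^{q-1}-z^{q-1}|\dd\omega\to0\,.
\]
By Theorem \ref{thm:main}, along a subsequence there is a sum $V$ of $\nu$ bubbles with $d_{il}\to\infty$ and $\|z-V\|\to0$. In particular, $\|v-V\|_q\to0$.

If $\nu=0$, then $E(v)\to0$ and we are done. Otherwise, Lemma \ref{lem:hardy} and H\"older's inequality reduce the claim to
\[
\int V^{2k}|\nabla(v/V)|^{2k}\dd\omega\to0\,.
\]
By Lemma \ref{lem:comp}, the integral over $\{v>2V\}$ is at most a multiple of
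\[
\mu_v(\{v>2V\})\le2\int\frac{(v-V)_+}v\dd\mu_v\le2\Theta(v)\|(v-V)_+\|+2\int(v-V)_+v^{q-1}\dd\omega\,,
\]
which tends to $0$. Lemma \ref{lem:size}, in the gauge of each bubble, shows that $z\gtrsim V$. So on $\{v\le2V\}$ we have
\[
V|\nabla(v/V)|\lesssim v\,|\nabla\log(v/z)|+V|\nabla(z/V)|\,.
\]
The two terms on the right tend to $0$ in $L^{2k}$, by Lemma \ref{lem:mono} and Lemma \ref{lem:hardy}, respectively.
\end{proof}

\section{Optimality of the rates}

\begin{proposition}\label{prop:sharp}
For each $\nu\ge1$ there are admissible $v_j$ with $\|v_j\|_q^q\to\nu|\Sn|$ and $0<\delta(v_j)\to0$ that have the following property. For any choice of bubbles with $\mathcal D\to0$, the first two terms in \eqref{eq:dist} are each $\gtrsim\delta(v_j)$. If $\nu\ge2$, so is the third.
\end{proposition}

\begin{proof}
Let $\epsilon\to0$ and $m=\epsilon^{n-2k}$. Consider metrics $\mathrm ds^2+R(s)^2g_{\mathbb S^{n-1}}$ with
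\[
R_s^2=1-R^2\big(1+H(R)R^{-n}\big)^{1/k},
\]
where $H\ge0$ is nondecreasing. Their tangential eigenvalue $\lambda=(1+HR^{-n})^{1/k}$ is positive, and \eqref{eq:ham} gives $p_k=1+H'(R)/(nR^{n-1})\ge1$. Hence they are $k$-admissible.

For $H\equiv m$ there is a periodic solution that oscillates between $\epsilon(1+o(1))$ and $1-O(m)$. Take $\nu$ consecutive humps of it. On the first ascending branch, use instead $H=m(1-\chi(4R-1))$. On the last descending branch, use $H=m(1-\chi(R/(2\epsilon)-1))$. Both ends then close up as round caps, and we obtain a smooth metric $g_v$ on $\Sn$. Since $|R_s|\simeq1$ where $H'\ne0$, we have $\delta(v)\simeq m$.

Each hump converges to a unit sphere, and the volume tends to $\nu|\Sn|$. Thus any family of bubbles with $\mathcal D\to0$ has $\nu$ members, whose parameters lie within $o(1)$ of those of the humps.

Let $t$ be the conformal parameter, $\mathrm dt=\mathrm ds/R$. The estimate
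\begin{equation}\label{eq:Rs}
1-R_s^2\simeq R^2+(\epsilon/R)^{2a},
\end{equation}
valid where $H=m$, shows that a period has $t$-length $2\log(1/\epsilon)+O(1)$. Up to $O(1)$, this is the hyperbolic distance between consecutive bubbles. Their interaction is therefore $\simeq m$.

Next, use the gauge of the last hump, with $t=0$ at its top, so that $v=(R\cosh t)^a$. Consider the part of the last descending branch where $4\epsilon\le R\le8\epsilon$. It is an annulus of $g_*$-volume $\simeq\epsilon^n$. By \eqref{eq:Rs}, on this annulus $v\simeq1$ and $|\partial_t\log v|=a|R_s+\tanh t|\gtrsim1$, and hence $|\nabla v|\gtrsim1/\epsilon$. The gradient of $\sum_iU_i$ is bounded there. By Lemma \ref{lem:hardy}, $\|v-\sum_iU_i\|^{2k}\gtrsim\epsilon^{n-2k}=m$ in every gauge.

Finally, replace $v$ by $(1+Mm)v$ with a large constant $M$. This preserves the two lower bounds and the estimate $\delta\lesssim m$. By Theorem \ref{thm:main}, the original volume was $\nu|\Sn|+O(m)$. The new one therefore exceeds $\nu|\Sn|+m$, and the second term in \eqref{eq:dist} is at least $m$.
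\end{proof}

\begin{thebibliography}{99}

\bibitem{ACG} C.~A. Antonini, G.~Ciraolo, and M.~Gatti, \emph{On the anisotropic critical $p$-Laplace equation: classification, decomposition, and stability results}, arXiv:2604.13758.

\bibitem{BT} E.~Bedford and B.~A. Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. \textbf{37} (1976).

\bibitem{BE} G.~Bianchi and H.~Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. \textbf{100} (1991).

\bibitem{CNS} L.~Caffarelli, L.~Nirenberg, and J.~Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III}, Acta Math. \textbf{155} (1985).

\bibitem{CHY} S.-Y.~A. Chang, Z.-C. Han, and P.~Yang, \emph{Classification of singular radial solutions to the $\sigma_k$ Yamabe equation on annular domains}, J. Differential Equations \textbf{216} (2005).

\bibitem{CFM} G.~Ciraolo, A.~Figalli, and F.~Maggi, \emph{A quantitative analysis of metrics on $\R^n$ with almost constant positive scalar curvature, with applications to fast diffusion flows}, Int. Math. Res. Not. (2018).

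\bibitem{DSW} B.~Deng, L.~Sun, and J.~Wei, \emph{Sharp quantitative estimates of Struwe's decomposition}, Duke Math. J. \textbf{174} (2025).

\bibitem{FG} A.~Figalli and F.~Glaudo, \emph{On the sharp stability of critical points of the Sobolev inequality}, Arch. Ration. Mech. Anal. \textbf{237} (2020).

\bibitem{FP} R.~L. Frank and J.~W. Peteranderl, \emph{The sharp $\sigma_2$-curvature inequality on the sphere in quantitative form}, arXiv:2412.12819.

\bibitem{GW03} P.~Guan and G.~Wang, \emph{Local estimates for a class of fully nonlinear equations arising from conformal geometry}, Int. Math. Res. Not. (2003).

\bibitem{GW04} P.~Guan and G.~Wang, \emph{Geometric inequalities on locally conformally flat manifolds}, Duke Math. J. \textbf{124} (2004).

\bibitem{He} J.~Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{270} (1970).

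\bibitem{Hs} C.-C. Hsiung, \emph{Some integral formulas for closed hypersurfaces}, Math. Scand. \textbf{2} (1954).

\bibitem{KP} T.~K\"onig and J.~W. Peteranderl, \emph{An almost-almost-Schur lemma on the 3-sphere}, preprint (2025).

\bibitem{LL} A.~Li and Y.~Y. Li, \emph{On some conformally invariant fully nonlinear equations, II. Liouville, Harnack and Yamabe}, Acta Math. \textbf{195} (2005).

\bibitem{LZ} G.~Liu and Y.~R.-Y. Zhang, \emph{Sharp stability for critical points of the Sobolev inequality in the absence of bubbling}, preprint (2025).

\bibitem{MW} X.-N. Ma and W.~Wu, \emph{$\sigma_k$-Yamabe measure}, arXiv:2407.17736.

\bibitem{MeW} C.~Mercuri and M.~Willem, \emph{A global compactness result for the $p$-Laplacian involving critical nonlinearities}, Discrete Contin. Dyn. Syst. \textbf{28} (2010).

\bibitem{Ob} M.~Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. \textbf{6} (1971).

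\bibitem{P} J.~W. Peteranderl, \emph{The sharp $\sigma_k$-curvature inequality on locally conformally flat manifolds in quantitative form}, arXiv:2609.13133.

\bibitem{So} S.~Solimini, \emph{A note on compactness-type properties with respect to Lorentz norms of bounded subsets of a Sobolev space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{12} (1995).

\bibitem{St} M.~Struwe, \emph{A global compactness result for elliptic boundary value problems involving limiting nonlinearities}, Math. Z. \textbf{187} (1984).

\bibitem{TW} N.~S. Trudinger and X.-J. Wang, \emph{Hessian measures II}, Ann. of Math. \textbf{150} (1999).

\bibitem{V00} J.~A. Viaclovsky, \emph{Conformal geometry, contact geometry, and the calculus of variations}, Duke Math. J. \textbf{101} (2000).

\bibitem{V02} J.~A. Viaclovsky, \emph{Estimates and existence results for some fully nonlinear elliptic equations on Riemannian manifolds}, Comm. Anal. Geom. \textbf{10} (2002); arXiv:math/0104227.

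\bibitem{WWZ} M.-T. Wang, Y.-K. Wang, and X.~Zhang, \emph{Minkowski formulae and Alexandrov theorems in spacetime}, J. Differential Geom. \textbf{105} (2017).

\bibitem{Wu} W.~Wu, \emph{Rigidity, sharp inequalities, and stability for $\sigma_2$-curvature by a reference curvature technique}, arXiv:2609.10523.

\end{thebibliography}

\end{document}
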